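\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

\begin{center}
\Large\bf Rationally connected varieties with arithmetic\\
groups of birational automorphisms
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
For $3\leq n\leq 9$ we construct a rationally connected variety
whose full group of birational automorphisms is ${\rm PGL}_n(\Z)$.
Thus such a group can be infinite and have Kazhdan's property (T).
We also construct Fano varieties for which this group is arithmetic
of arbitrarily large rank. Both proofs apply the method of maximal
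singularities to a finite quotient. The first uses inversion of
adjunction, the second a bound for the log canonical threshold of a
Laurent polynomial.

Bibliography: 22 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Groups of birational automorphisms.} The ground field is
$\C$. For a variety $X$ we write $\Bir X$ for the group of its
birational automorphisms. A {\it uniruled fibration} on $X$ is a
dominant rational map $X\dashrightarrow S$ with $0<\dim S<\dim X$
whose general fiber is uniruled. Two groups are {\it commensurable}
if they have isomorphic subgroups of finite index.

We are concerned with the inverse problem for $\Bir X$: which groups
occur when $X$ is rationally connected? The known infinite examples
fall mainly into two classes.

\begin{itemize}
\item For birationally rigid Fano varieties, the method of maximal
singularities [1] presents $\Bir X$ by means of the biregular
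automorphisms and explicit involutions, with few relations between
them [2--4].

\item For conic bundles of dimension at least three and for
fibrations into cubic surfaces over a curve, $\Bir X$ is very large.
The Sarkisov program gives homomorphisms onto infinite direct sums
of groups of order two [5,6].
\end{itemize}

Lattices in Lie groups of higher rank behave in the opposite way:
they have almost no quotients. Their birational actions are studied
in [7,8]. They occur as subgroups of Cremona groups and, up to
commensurability, as the full groups $\Bir X$ of Kummer varieties,
which are not uniruled. The question we answer is the following.

{\it Can the full group of birational automorphisms of a rationally
connected variety be an arithmetic group of higher rank? Can it be
an infinite group with property {\rm (T)}?}

We know of no earlier example of either kind.\vspace{0.3cm}

{\bf 0.2. The main results.} Both parts of the question have a
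positive answer.

{\bf Theorem 1.} {\it For every $n$ with $3\leq n\leq 9$ there is a
smooth projective rationally connected variety $X$ of dimension
$n+16$ such that
$$
\Bir X\cong{\rm PGL}_n(\Z).
$$
In particular, the groups ${\rm SL}_n(\Z)$ with $n=3,5,7,9$ occur.}

{\bf Corollary 1.} {\it There is a rationally connected variety $X$
such that $\Bir X$ is infinite and has property {\rm (T)}, and all
its non-trivial normal subgroups have finite index.}

{\bf Proof of the corollary.} The group ${\rm SL}_3(\Z)$ has these
properties [9].

The rank can be made arbitrarily large, even for Fano varieties.

{\bf Theorem 2.} {\it Let $l$ be an odd prime, and let $p$ be a
sufficiently large prime with $p\equiv1\pmod l$ and
$p\not\equiv1\pmod{l^2}$. Put $s=(l-1)(p-1)/(2l)$. There is a
unirational Fano variety $X$ of dimension $l(l-1)(p-1)$, with
terminal $\Q$-factorial singularities and Picard number one, such
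that}

(i) {\it $X$ has no uniruled fibration;}

(ii) {\it $\Bir X$ is commensurable with $\Gamma\times\Z^{s-1}$,
where $\Gamma$ is an irreducible cocompact arithmetic lattice in
${\rm SL}_l(\C)^s$.}

We do not know whether Theorem 1 holds for $n\geq10$. Nor do we know
whether an infinite group with property (T) occurs for a Fano
variety: the factor $\Z^{s-1}$ prevents this in Theorem 2.
\vspace{0.3cm}

{\bf 0.3. The constructions.} A smooth Fano variety $F$ with
${\rm Pic}\,F=\Z K_F$ is {\it divisorially canonical} if the pair
$(F,\frac1mD)$ is canonical for every $m\geq1$ and every
$D\in|-mK_F|$. The coefficients of $\frac1mD$ are at most one, so
these pairs are also log canonical. We use two theorems of Pukhlikov
[10]:

{\it A general hypersurface of degree $M\geq6$ in $\PP^M$ is
divisorially canonical. Every birational automorphism of a direct
product of divisorially canonical Fano varieties is biregular.}

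From now on $F\subset\PP^6$ is a general sextic. Its automorphism
group is trivial [11]. Hence $\Bir(F^3)$ is the symmetric group
$S_3$, permuting the factors.

Let ${\cal E}$ be an elliptic curve with invariant $j$ over the
field $\C(j)$. Let ${\cal K}={\cal E}^n/\pm1$ be the Kummer variety
of its $n$-th power. Choose a Galois cover $C\to\PP^1_j$ with group
$S_3$, branched over six general points with a transposition as the
monodromy at each of them. Then $C$ has genus 4, and no non-trivial
automorphism of $\PP^1$ preserves the branch set. Let $Y$ be a
smooth projective $S_3$-equivariant model over $\C$ of the function
field of ${\cal K}\otimes_{\C(j)}\C(C)$. The variety of Theorem 1 is
a resolution of the quotient
$$
X_n=(Y\times F^3)/S_3
$$
by the diagonal action.

{\bf Proposition 0.1.} {\it For $n\leq9$ the variety $X_n$ is
rationally connected.}

{\bf Proof.} A general point of $Y/S_3$ is an isomorphism class of
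an elliptic curve with $n$ points on it. We recall the classical
parametrization of this space. Nine general points
$p_1,\dots,p_9\in\PP^2$ lie on a unique cubic. Its Jacobian carries
the nine classes
$$
p_1-p_9,\ \dots,\ p_8-p_9,\quad H-3p_9,
$$
where $H$ is the class of a line. A general elliptic curve with nine
general classes is obtained in this way: take $p_9$ to be the origin
and solve for $p_1,\dots,p_8$ and $H$. Forgetting some of the
classes, we see that $Y/S_3$ is unirational for $n\leq9$. The
general fiber of $X_n\to Y/S_3$ is the Fano variety $F^3$, so $X_n$
is rationally connected by [12]. Q.E.D.

Now let $l,p,s$ be as in Theorem 2. Let $\sigma$ be an automorphism
of order $l$ of the field $L=\Q(\zeta_p,\zeta_l)$ that fixes
$\zeta_l$. Its fixed field $K$ is a totally complex abelian field of
degree $2s$. Consider the cyclic algebra
$$
{\cal D}=L\oplus L\beta\oplus\dots\oplus L\beta^{l-1},\qquad
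\beta x=\sigma(x)\beta,\quad\beta^l=\zeta_l,
$$
and the subgroup $G=\langle-1,\zeta_p,\beta\rangle\subset{\cal D}^*$
of order $2pl^2$. The $\Z$-span of $G$ is an order in ${\cal D}$,
and it has a basis consisting of elements of $G$.

{\bf Proposition 0.2 [13].} {\it ${\cal D}$ is a division algebra
with center $K$.}

{\bf Proof.} At a prime of $K$ above $p$ the residue field is
${\mathbb F}_p$, and $L/K$ is totally and tamely ramified. A unit is
therefore a local norm only if its residue is an $l$-th power. This
fails for $\zeta_l$, because $l^2\nmid p-1$. So ${\cal D}$ is a
non-split algebra of prime degree. Q.E.D.

The variety of Theorem 2 is birational to $T/G$, where $T$ is an
algebraic torus whose lattice of one-parameter subgroups is a
suitable left ideal of a maximal order in ${\cal D}$.\vspace{0.3cm}

{\bf 0.4. Sources of the methods.} Excluding maximal singularities
by restricting a single divisor to a divisorially canonical fiber is
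the method of [10]. Lemma 1.2 is a quantitative form of it, adapted
to ramified valuations. Lemma 2.1 is an analogue for tori of the
theorems of Koll\'ar and of Ein and Lazarsfeld on theta divisors
[14], and it is proved by the standard Frobenius splitting of a
toric variety. The estimate at fixed points in Sec.~2.2 is the
Reid--Tai computation. The use of ideal classes in the birational
geometry of tori goes back to Swan and Voskresenskii. Equivariant
rigidity of toric varieties, for groups containing many
translations, is studied in [15]. Our groups contain no
translations.

\section{Twisted products}

This section contains the proof of Theorem 1. We first write down
the Noether--Fano inequality for a finite quotient. We then compute
$\Bir X$ for a class of twisted products (Theorem 3) and apply the
result to $X_n$.\vspace{0.3cm}

{\bf 1.1. Maximal singularities on a quotient.} Let a finite group
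$G$ act faithfully on a smooth projective variety $W$, and put
$X=W/G$. A {\it movable system} $\Sigma$ on $X$ is given by a
subspace of $\C(X)$ of finite dimension at least two. On every
normal projective model $Z$ of $\C(X)$ or of $\C(W)$ it defines a
linear system $\Sigma_Z$ without fixed components.

For a prime divisor $E$ over $W$ we use the following notation:

\begin{itemize}
\item $A(E)$ is the log discrepancy of $E$ with respect to $W$;
\item $\nu_E(\Sigma)$ is the order along $E$ of the base ideal of
$\Sigma_W$;
\item $r(E)$ is the order of the inertia group of $E$. This is the
cyclic group of those elements of $G$ that fix $\ord_E$ and act
trivially on $\C(E)$.
\end{itemize}

Let $\widetilde X\to X$ be a resolution on which $\Sigma$ is free.
Let $W'$ be the normalization of $\widetilde X$ in $\C(W)$. It comes
with a finite morphism $\rho\colon W'\to\widetilde X$ and a
birational morphism $\mu\colon W'\to W$. For $t\in\Q$ the
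ramification formula gives
\begin{equation}\label{e1}
\rho^*(K_{\widetilde X}+t\Sigma_{\widetilde X})\sim_{\Q}
\mu^*(K_W+t\Sigma_W)+
\sum_{E\subset W'}\bigl(A(E)-t\nu_E(\Sigma)-r(E)\bigr)E .
\end{equation}
Thus the Noether--Fano inequality for $X$ takes the form
$t\nu_E(\Sigma)>A(E)-r(E)$.

{\bf Lemma 1.1.} {\it Suppose that $\Sigma$ is the pull back of a
very ample system under a uniruled fibration. Then
$K_{\widetilde X}+t\Sigma_{\widetilde X}$ is not pseudoeffective for
any $t$.}

{\bf Proof.} The fibration is a morphism on $\widetilde X$. Free
rational curves in its general fibers cover a dense subset of
$\widetilde X$. On these curves $K_{\widetilde X}$ has negative
degree and $\Sigma_{\widetilde X}$ has degree zero. Q.E.D.
\vspace{0.3cm}

{\bf 1.2. An inequality on a product.} In this section a {\it
valuation} means $k\ord_E$, where $k\geq0$ is an integer and $E$ is
a prime divisor over a smooth projective variety. We put
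$A(k\ord_E)=kA(E)$. The restriction of a valuation under a dominant
morphism is again of this form.

Let $U$ be a smooth projective variety, $w$ a valuation of
$U\times F$, and $v$ its restriction to $U$. Since $F$ is proper,
$w$ has a center on $F_{\kappa(v)}$, where $\kappa(v)$ is the
residue field of $v$. We call it the {\it relative center} of $w$.

Let $\Lambda$ be a non-zero space of sections of
${\cal L}\boxtimes{\cal O}_F(-mK_F)$, where $m\geq1$ and ${\cal L}$
is a line bundle on $U$. The restrictions of these sections to the
subvarieties $U\times\{x\}$, $x\in F$, span a subspace
$\Lambda'\subset H^0(U,{\cal L})$, the {\it space of coefficients}
of $\Lambda$. We write $w(\Lambda)$ and $v(\Lambda')$ for the values
of $w$ and $v$ on the corresponding base ideals.

{\bf Lemma 1.2.} {\it The number
$$
\eta=\Bigl(A(w)-\frac1mw(\Lambda)\Bigr)-
\Bigl(A(v)-\frac1mv(\Lambda')\Bigr)
$$
is non-negative. If the relative center of $w$ has codimension at
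least two, then $\eta\geq1$.}

{\bf Proof.} We may assume that $w=\ord_E$. Let $D$ be the divisor
of a general section in $\Lambda$.

Suppose that $v$ is trivial. The restriction of
$(U\times F,\frac1mD)$ to a general fiber over $U$ is canonical and
log canonical. So the pair itself has these properties over an open
subset of $U$. The center of $E$ dominates $U$, and $\eta$ is the
log discrepancy of $E$ with respect to this pair. Both claims
follow.

Suppose now that $v=k\ord_S$ with $k\geq1$. Take a smooth birational
model of $U$, dominating $U$, on which $S$ is a divisor. Let $U^+$
be a small neighbourhood of the generic point of $S$ in it. The pull
back of $D$ to $U^+\times F$ is
$$
\ord_S(\Lambda')\,(S\times F)+D^+,
$$
where $D^+$ does not contain $S\times F$. Since
$K_{U^+/U}=(A(S)-1)S$, the number $\eta$ is the log discrepancy of
$E$ with respect to the pair
$$
\Bigl(U^+\times F,\ S\times F+\frac1mD^+\Bigr).
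$$
The center $Z$ of $E$ lies in $S\times F$ and dominates $S$. If
$Z=S\times F$, then $\eta=0$.

Otherwise we apply the precise inversion of adjunction [16]. It says
that for a smooth divisor $H$ in a smooth variety $V$, an effective
$\Q$-divisor $R$ not containing $H$ and a proper closed subset
$Z\subset H$,
$$
{\rm mld}(Z;V,H+R)={\rm mld}(Z;H,R|_H).
$$
Here ${\rm mld}$ is the infimum of the log discrepancies of the
divisors with center contained in $Z$. After shrinking $U^+$, the
pair $(S\times F,\frac1mD^+|_{S\times F})$ is canonical and log
canonical, as in the first case. Hence $\eta\geq0$, and $\eta\geq1$
if $Z$ has codimension at least two in $S\times F$. Q.E.D.
\vspace{0.3cm}

{\bf 1.3. Birational automorphisms of a twisted product.}

{\bf Theorem 3.} {\it Let $S_3$ act faithfully on a smooth
projective variety $Y$ which is not uniruled, and put
$X=(Y\times F^3)/S_3$. Then $\varphi\mapsto\varphi\times{\rm id}$
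induces an isomorphism of the centralizer of $S_3$ in $\Bir Y$ onto
$\Bir X$.}

{\bf Proof.} Put $W=Y\times F^3$ and $k=\C(Y)^{S_3}\subset\C(X)$.

{\it Step 1: there are no maximal singularities.} Let $\Sigma$ be a
movable system on $X$. The class of $\Sigma_W$ is invariant, so it
has the form
$$
{\cal L}\boxtimes{\cal O}_{F^3}(-mK_{F^3}),\qquad m\geq0 .
$$
Assume that $m\geq1$. Let $\Lambda_3$ be the space of sections
defining $\Sigma_W$. Define $\Lambda_{i-1}$ on $Y\times F^{i-1}$ to
be the space of coefficients of $\Lambda_i$. After replacing $Y$ by
an equivariant resolution of the base ideal of $\Lambda_0$, we may
assume that $\Lambda_0$ has no base points. We claim that
\begin{equation}\label{e2}
A(E)-\frac1m\nu_E(\Sigma)\geq r(E)
\end{equation}
for every prime divisor $E$ over $W$.

Let $v_i$ be the restriction of $\ord_E$ to $Y\times F^i$, and put
$$
a_i=A(v_i)-\frac1mv_i(\Lambda_i).
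$$
The left side of (\ref{e2}) is $a_3$. Lemma 1.2 gives
$a_3\geq a_2\geq a_1\geq a_0=A(v_0)$.

Suppose that $v_0$ is trivial. Then $\C(Y)$ embeds in $\C(E)$, so
$r(E)=1$. Let $i$ be the first index for which $v_i$ is non-trivial.
If the center of $v_i$ on $Y\times F^i$ has codimension at least
two, then $a_i\geq1$ by Lemma 1.2. If the center is a divisor, then
$v_i(\Lambda_i)=0$, because $\Sigma_W$ has no fixed components.
Again $a_i\geq1$, and (\ref{e2}) holds.

Suppose that $v_0$ is non-trivial, so that $a_0\geq1$. The inertia
group is generated by a cycle of length $r=r(E)\leq3$. It acts
trivially on $\C(E)$. Hence the projections of $W$ to the $r$
factors $F$ belonging to this cycle define the same point of
$F(\C(E))$. For every index $i$ of the cycle except the smallest,
the relative center of $v_i$ is therefore a $\kappa(v_{i-1})$-point
of $F$. It has codimension 5, so $a_i\geq a_{i-1}+1$. Thus
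$a_3\geq1+(r-1)$, and (\ref{e2}) is proved.

The class $K_W+\frac1m\Sigma_W$ is the pull back of
$K_Y+\frac1m{\cal L}$. The bundle ${\cal L}$ is globally generated.
The class $K_Y$ is pseudoeffective, since $Y$ is not uniruled [17].
By (\ref{e1}) and (\ref{e2}), the class
$K_{\widetilde X}+\frac1m\Sigma_{\widetilde X}$ is pseudoeffective.

{\it Step 2: the fibration is preserved.} Let $\chi\in\Bir X$. Its
composition with the projection $X\to Y/S_3$ is a uniruled
fibration. Let $\Sigma$ be the pull back of a very ample system
under this composition. Step 1 and Lemma 1.1 show that $m=0$. This
means that $\chi^*k\subset k$. The same applies to $\chi^{-1}$, so
$\chi^*k=k$.

{\it Step 3: descent.} Let $\bar k\supset\C(Y)$ be an algebraic
closure of $k$, and let $\theta\colon{\rm Gal}(\bar k/k)\to S_3$ be
the restriction to $\C(Y)$. We have
$\C(X)\otimes_k\bar k=\bar k(F^3)$. The Galois group of this field
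over $\C(X)$ consists of the automorphisms $(\tau,\theta(\tau))$,
where $\tau$ acts on $\bar k$ and $\theta(\tau)$ permutes the
factors.

Extend $\chi^*|_k$ to an automorphism $\alpha$ of $\bar k$. This
extends $\chi^*$ to $\bar k(F^3)$. The field $\bar k$ is isomorphic
to $\C$ over a countable field of definition of $F$, so
$\Bir(F^3_{\bar k})=S_3$. The extension of $\chi^*$ is therefore of
the form $(\alpha,\gamma)$ with $\gamma\in S_3$. As $\theta$ is
surjective, we may change $\alpha$ so that $\gamma=1$.

The automorphism $(\alpha,1)$ preserves $\C(X)$, so it normalizes
the Galois group. Hence $\theta(\alpha\tau\alpha^{-1})=\theta(\tau)$
for all $\tau$. It follows that $\alpha$ preserves $\C(Y)$ and
induces a map $\varphi\in\Bir Y$ commuting with $S_3$. The map
$\chi$ is induced by $\varphi\times{\rm id}$.

Finally, if $\varphi\times{\rm id}$ induces the identity on $X$,
then it belongs to the diagonal subgroup $S_3$. Its action on $F^3$
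is trivial, so $\varphi={\rm id}$. Q.E.D.\vspace{0.3cm}

{\bf 1.4. Proof of Theorem 1.} We return to the notation of
Sec.~0.3 and assume that $n\geq3$.

{\bf Proposition 1.1.} {\it The group of birational automorphisms of
${\cal K}$ over $\C(j)$ is ${\rm PGL}_n(\Z)$.}

{\bf Proof.} We first work over the algebraic closure of $\C(j)$,
which we identify with $\C$ as an abstract field. The singular points
of ${\cal K}$ are of type $\frac12(1,\dots,1)$. They are terminal
since $n\geq3$, and the canonical class is numerically trivial. So
${\cal K}$ is not uniruled, and each of its birational automorphisms
is an isomorphism in codimension one [18, Sec.~3.8].

Remove from the smooth locus of ${\cal K}$ any closed subset of
codimension at least two. The fundamental group of what remains is
$\Z^{2n}\rtimes\{\pm1\}$. The subgroup $\Z^{2n}$ is characteristic:
it consists of the elements with finitely many conjugates. Hence
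every birational automorphism of ${\cal K}$ lifts to a birational
automorphism of ${\cal E}^n$ commuting with $-1$.

Such a lift is biregular. Since ${\rm End}\,{\cal E}=\Z$, it has the
form $x\mapsto ux+a$ with $u\in{\rm GL}_n(\Z)$ and $2a=0$. So over
the algebraic closure the group is
$$
{\cal E}[2]^n\rtimes{\rm PGL}_n(\Z).
$$
The Galois group of $\C(j)$ acts trivially on the second factor. It
permutes the three non-zero points of ${\cal E}[2]$ transitively.
The invariant elements therefore form the group ${\rm PGL}_n(\Z)$.
Q.E.D.

The variety $Y$ is fibered over the curve $C$ of genus 4, and the
general fiber is not uniruled. So $Y$ is not uniruled, and Theorem 3
applies.

Let $\varphi\in\Bir Y$ commute with $S_3$. The general fiber of
$Y\to C$ has no non-zero holomorphic 1-forms, so it has no
non-constant map to $C$. Hence $\varphi$ induces an automorphism of
$C$, which commutes with $S_3$. This automorphism descends to $\PP^1$
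and preserves the branch set, so it acts trivially on $\PP^1$. It is
therefore a central element of $S_3$, that is, the identity.

Thus $\varphi$ is a birational automorphism of ${\cal K}$ over
$\C(C)$ which commutes with ${\rm Gal}(\C(C)/\C(j))$. In other words,
it is defined over $\C(j)$. Conversely, every birational automorphism
of ${\cal K}$ over $\C(j)$ gives an element of the centralizer.
Theorem 3 and Proposition 1.1 now show that
$\Bir X_n\cong{\rm PGL}_n(\Z)$.

The dimension of $X_n$ is $(n+1)+15$. For $n\leq9$ this variety is
rationally connected by Proposition 0.1. This proves Theorem 1.

\section{Quotients of algebraic tori}

This section contains the proof of Theorem 2. We compute $\Bir(T/G)$
under a condition on the lattice of the torus $T$ (Theorem 4). Then
we show that the algebra ${\cal D}$ contains lattices satisfying this
condition.\vspace{0.3cm}

{\bf 2.1. Singularities of Laurent polynomials.} Let $M$ and $N$ be
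dual lattices of rank $n$, and let $T={\rm Spec}\,\C[M]$. Let
$f\in\C[M]$ be a non-zero Laurent polynomial with Newton polytope
$\Delta$. Let $W\supset T$ be a smooth projective toric variety whose
fan refines the normal fan of $\Delta$. Denote by $B=W\setminus T$
the reduced boundary and by $D$ the closure in $W$ of the divisor of
$f$ on $T$.

{\bf Lemma 2.1.} {\it Let $c>0$ be a rational number such that
$c(\Delta-\Delta)\cap M=\{0\}$. Then the pair $(W,B+cD)$ is log
canonical.}

{\bf Proof.} In the affine chart of a maximal cone, $B$ is given by
$x_1\cdots x_n=0$. The divisor $D$ is given by the polynomial
$g=x^{-u}f$, where $u$ is the vertex of $\Delta$ corresponding to the
cone. Thus $g(0)\neq0$, and all exponents of $g$ lie in
$\Delta-\Delta$.

Reduce $g$ to a finite field of large characteristic, keeping
$g(0)\neq0$. Let $q$ be a large power of the characteristic, and put
$a=\lceil cq\rceil$. By compactness, the hypothesis of the lemma
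remains true if $c$ is slightly increased. Hence the constant term is
the only term of $g^a$ whose exponent lies in $qM$.

The monomials with all exponents less than $q$ form a basis of the
polynomial ring over its subring of $q$-th powers. Expand
$$
(x_1\cdots x_n)^{q-1}g^a
$$
in this basis. By the previous paragraph, the coefficient of
$(x_1\cdots x_n)^{q-1}$ is the non-zero constant $g(0)^a$. So the
reduced pair is $F$-pure at every point of the chart. A pair whose
reductions are $F$-pure for a dense set of primes is log canonical
[19]. Q.E.D.\vspace{0.3cm}

{\bf 2.2. Birational automorphisms of the quotient.}

{\bf Definition 2.1.} A finite subgroup $G\subset{\rm GL}(N)$ is {\it
admissible} if the following conditions hold.

(a) The rank $n$ is at least 4, the representation $N\otimes\Q$ is
irreducible, $-1\in G$, and no element $g\neq1$ has the eigenvalue 1.

(b) The centralizer $\Aut_GN$ of $G$ in ${\rm GL}(N)$ is infinite.

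(c) For all non-zero $m\in M$ and $v\in N$ there is $g\in G$ with
$|\langle m,gv\rangle|\geq5$.

{\bf Theorem 4.} {\it Let $G$ be admissible, and let $G^+$ be its
normalizer in ${\rm GL}(N)$. Then $T/G$ has no uniruled fibration,
and
$$
\Bir(T/G)=\Aut(T/G)=(T^G\rtimes G^+)/G .
$$
In particular, $\Bir(T/G)$ is commensurable with $\Aut_GN$.}

{\bf Proof.} {\it Step 1: the polytope of a movable system.} Let
$\Sigma$ be a movable system on $T/G$. On $T$ it is given by a space
of Laurent polynomials without a common factor. This space is unique
up to multiplication by a monomial. So $G$ preserves the Newton
polytope of its general member $f$ up to translation.

Let $\Delta$ be the translate of this polytope whose vertices sum to
zero. It is a $G$-invariant rational polytope, and it is not a point.
By (a) it has dimension $n$ and $\Delta=-\Delta$. Put
$$
h(v)=\max_{u\in\Delta}\langle u,v\rangle,\qquad
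t=\Bigl(\min_{v\in N\setminus\{0\}}h(v)\Bigr)^{-1}.
$$
The finitely many vectors $v\in N$ with $th(v)=1$ are called {\it
minimal}.

Choose a smooth projective $G$-equivariant toric variety $W\supset T$
whose fan refines the normal fan of $\Delta$ and has all minimal
vectors among its ray generators $v_i$. Let $B_i$ be the boundary
divisor corresponding to $v_i$. Then
$$
K_W\sim-B,\qquad\Sigma_W\sim_{\Q}H=\sum h(v_i)B_i .
$$
Suppose that $m\in M$ lies in $2t(\Delta-\Delta)=4t\Delta$, and let
$v$ be minimal. Then $|\langle m,gv\rangle|\leq4$ for all $g\in G$,
so $m=0$ by (c). Lemma 2.1 with $c=2t$ now gives
\begin{equation}\label{e3}
t\nu_E(\Sigma)\leq\frac12A_B(E)
\end{equation}
for every prime divisor $E$ over $W$. Here $A_B(E)=A(E)-\ord_EB$ is
the log discrepancy with respect to $(W,B)$.

{\it Step 2: an effective adjoint divisor.} Define $v_E\in N$ by
$\langle m,v_E\rangle=\ord_E(x^m)$. The function $h$ is linear on the
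cones of the fan, so $\ord_EH=h(v_E)$. For $X=W/G$ the formula
(\ref{e1}) becomes
$$
\rho^*(K_{\widetilde X}+t\Sigma_{\widetilde X})\sim_{\Q}
\sum_{E\subset W'}b_\Sigma(E)E,
$$
where
$$
b_\Sigma(E)=A_B(E)-t\nu_E(\Sigma)+th(v_E)-r(E).
$$
We check that $b_\Sigma(E)\geq0$ for every $E$. There are three
cases.

\begin{itemize}
\item Let $v_E\neq0$. The inertia group fixes $v_E$, so $r(E)=1$ by
(a). The inequality (\ref{e3}) gives
\begin{equation}\label{e4}
b_\Sigma(E)\geq th(v_E)-1\geq0 .
\end{equation}

\item Let $E$ be a divisor on $T$. Then $A_B(E)=1$, $v_E=0$ and
$\nu_E(\Sigma)=0$. Also $r(E)=1$, since every $g\neq1$ has only
finitely many fixed points on $T$. Hence $b_\Sigma(E)=0$.

\item Let $v_E=0$, and suppose that $E$ is not a divisor on $T$. Then
$E$ is exceptional over $T$, and $A_B(E)=A(E)$. We claim that
\begin{equation}\label{e5}
A(E)\geq2r(E).
\end{equation}
Together with (\ref{e3}) this gives $b_\Sigma(E)\geq0$.
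\end{itemize}

For $r=r(E)=1$ the inequality (\ref{e5}) holds because $T$ is smooth.
For $r>1$ the center of $E$ is a fixed point of a generator $g$ of
the inertia group. Let $\xi$ be the primitive $r$-th root of unity by
which $g$ acts on the conormal line of $E$. Choose local coordinates
at the fixed point with $g^*z_i=\xi^{e_i}z_i$, where $0<e_i<r$. The
positive integer $\ord_Ez_i$ is congruent to $e_i$ modulo $r$. The
eigenvalues of $g$ are those of an integer matrix, so they are
permuted by complex conjugation. Therefore
$$
A(E)\geq\sum\ord_Ez_i\geq\sum e_i=\frac{rn}{2}\geq2r .
$$

The divisor $\sum b_\Sigma(E)E$ is thus effective and $G$-invariant.
It is the pull back of an effective $\Q$-divisor
$$
R_\Sigma\sim_{\Q}K_{\widetilde X}+t\Sigma_{\widetilde X}.
$$
By Lemma 1.1, the variety $T/G$ has no uniruled fibration.

{\it Step 3: $t$ and $R_\Sigma$ are intrinsic.} Let $R$ be an
effective $\Q$-divisor with
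$R\sim_{\Q}K_{\widetilde X}+t'\Sigma_{\widetilde X}$. No divisor on
$W$ has non-trivial inertia, so $\mu_*\rho^*R\sim_{\Q}t'H-B$. The
sections of the multiples of this toric divisor are described by the
polytope
$$
P=\{u\in M\otimes{\mathbb R}\ :\
\langle u,v_i\rangle\geq1-t'h(v_i)\ \mbox{for all}\ i\},
$$
which must therefore be non-empty.

Adding the inequalities for a minimal vector and its negative, we get
$t'\geq t$. If $t'=t$, then every $u\in P$ is orthogonal to all
minimal vectors. By (a) these span $N\otimes\Q$, so $P=\{0\}$ and
$\mu_*\rho^*R=tH-B$. Then $\rho^*(R-R_\Sigma)$ is $\mu$-exceptional
and $\Q$-linearly trivial, whence $R=R_\Sigma$.

So $t$ is the least rational number for which
$K_{\widetilde X}+t\Sigma_{\widetilde X}$ is $\Q$-linearly equivalent
to an effective divisor, and $R_\Sigma$ is the only such divisor.
Passing to a higher model $\widetilde X$ changes neither $t$ nor the
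coefficients of $R_\Sigma$ along the divisors already present.
Consequently the number $b_\Sigma(E)/r(E)$ depends only on the field
$\C(T)^G$, the system $\Sigma$, and the valuation of $\C(T)^G$
defined by $E$.

{\it Step 4: birational automorphisms are biregular.} We claim that
$b_\Sigma(E)=0$ for all $\Sigma$ if and only if $E$ is a divisor on
$T$. One direction was proved in Step 2.

Suppose that $v_E\neq0$. By Schur's lemma the infinite group
$\Aut_GN$ acts freely on $N\setminus\{0\}$. Fix any system $\Sigma$,
and choose $u\in\Aut_GN$ so that $uv_E$ is not minimal. Pulling
$\Sigma$ back by $u$ replaces $h$ by $h\circ u$. For the new system
(\ref{e4}) gives $b(E)>0$.

Suppose that $E$ is exceptional over $T$. Let $\Sigma$ be spanned by
1 and a non-constant $G$-invariant Laurent polynomial. It has no base
points on $T$. Hence $b_\Sigma(E)=A(E)-r(E)$, which is positive by
(\ref{e5}). The claim is proved.

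By Step 3 and the claim, $\Bir(T/G)$ permutes the prime divisors of
the normal affine variety $T/G$. It therefore preserves the
intersection $\C[M]^G$ of their valuation rings. Thus
$\Bir(T/G)=\Aut(T/G)$.

{\it Step 5: the biregular automorphisms.} Let $T^\circ\subset T$ be
the complement of the finite set of points with non-trivial
stabilizer. The smooth locus of $T/G$ is $T^\circ/G$, and its
fundamental group is $N\rtimes G$. The subgroup $N$ consists of the
elements with finitely many conjugates, so it is characteristic.
Hence every automorphism of $T/G$ lifts to $T^\circ$, and the lift
extends to an automorphism of the variety $T$ normalizing $G$.

The automorphism group of the variety $T$ is $T\rtimes{\rm GL}(N)$.
The normalizer of $G$ in it is $T^G\rtimes G^+$. This proves the
formula. The last assertion follows, since $T^G$ is finite and
$\Aut_GN$ is a virtually torsion-free subgroup of finite index in
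$G^+$. Q.E.D.\vspace{0.3cm}

{\bf 2.3. Existence of admissible lattices.} Let $K$, ${\cal D}$ and
$G$ be as in Sec.~0.3. We fix $l$ and let $p$ grow, so the implied
constants below depend only on $l$. Put
$$
n=\dim_{\Q}{\cal D}=l(l-1)(p-1).
$$
Let ${\cal R}$ be the $\Z$-span of $G$ and ${\cal O}\supset{\cal R}$
a maximal order. A {\it left ideal} means a full lattice
$I\subset{\cal D}$ with ${\cal O}I=I$. Its reduced norm $\nrd I$ is a
fractional ideal of $K$. We need three standard facts
[20, Sec.~24].

\begin{itemize}
\item For $x\in{\cal D}^*$ we have $\nrd(Ix)=\nrd(x)\nrd I$.
\item If $I\subset J$, then ${\mathfrak c}=\nrd I\,(\nrd J)^{-1}$ is
an integral ideal, and $[J:I]=({\rm N}{\mathfrak c})^l$.
\item Every prime ideal of $K$ is the reduced norm of a left ideal.
Hence every ideal class of $K$ contains some $\nrd I$.
\end{itemize}

{\bf Proposition 2.1.} {\it For $p$ sufficiently large there is a
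left ideal $I$ such that $G$, acting on $N=I$ by left multiplication,
is admissible.}

{\bf Proof.} The condition (a) holds for every $I$, because
${\cal D}$ is a division algebra spanned by $G$. The group $\Aut_GI$
contains the units of $K$, which have rank $s-1>0$. So (b) also holds
for every $I$. Call $I$ {\it bad} if (c) fails. We show that the
reduced norms of the bad ideals do not meet all ideal classes of $K$.

Let $\Tr\colon{\cal D}\to\Q$ be the reduced trace followed by the
trace of $K/\Q$. For a full lattice $J$ put
$J^\sharp=\{x:\Tr(xJ)\subset\Z\}$. We identify $M$ with $I^\sharp$ by
means of the pairing $\langle m,v\rangle=\Tr(mv)$.

Let $I$ be bad. Take non-zero $m\in I^\sharp$ and $v\in I$ violating
(c), and put $x=vm\neq0$. Then
\begin{equation}\label{e6}
\Tr(gx)=\langle m,gv\rangle\in\{-4,\dots,4\}\quad
\mbox{for all}\ g\in G .
\end{equation}
Since $G$ spans ${\cal D}$, at most $9^{|G|}=e^{O(p)}$ elements $x$
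satisfy (\ref{e6}).

We have the inclusions
$$
{\cal R}x\subset{\cal O}x\subset Im\subset{\cal O}^\sharp\subset
{\cal R}^\sharp .
$$
It follows that $\nrd(Im)(\nrd{\cal O}^\sharp)^{-1}$ is a divisor of
the integral ideal
$$
{\mathfrak c}_x=\nrd(x)(\nrd{\cal O}^\sharp)^{-1}.
$$
This divisor determines the class of $\nrd I$. Let $g_1,\dots,g_n$ be
a basis of ${\cal R}$ consisting of elements of $G$. By (\ref{e6})
and Hadamard's inequality,
$$
({\rm N}{\mathfrak c}_x)^l=[{\cal O}^\sharp:{\cal O}x]\leq
[{\cal R}^\sharp:{\cal R}x]=
|\det(\Tr(g_ig_jx))|\leq(4\sqrt n)^n .
$$

Every prime ${\mathfrak q}$ of $K$ satisfies
$({\rm N}{\mathfrak q})^l\geq p$. This is clear if ${\mathfrak q}$
divides $p$. Otherwise the residue field of a prime of $L$ above
${\mathfrak q}$ has at most $({\rm N}{\mathfrak q})^l$ elements and
contains a primitive $p$-th root of unity. So the number of prime
factors of ${\mathfrak c}_x$, counted with multiplicity, is at most
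$$
\frac{n\log(4\sqrt n)}{\log p}=O(p).
$$
Hence ${\mathfrak c}_x$ has $e^{O(p)}$ divisors. Summing over $x$, we
find that the reduced norms of the bad ideals lie in at most
$e^{O(p)}$ ideal classes.

It remains to bound the class number $h_K$ from below. Let $K^+$ be
the maximal real subfield of $K$. We write $d$ for the absolute value
of the discriminant and ${\rm Reg}$ for the regulator. The prime $p$
has ramification index at least $(p-1)/(2l)$ in both fields. So both
$\log d_K$ and $\log d_{K^+}$ are at least a positive constant times
$p\log p$, while the degrees are $O(p)$. Both fields are normal over
$\Q$, and the Brauer--Siegel theorem gives
$$
\log(h\cdot{\rm Reg})\sim\frac12\log d
$$
for each of them. Moreover, $d_K\geq d_{K^+}^2$ and
${\rm Reg}_K\leq2^s{\rm Reg}_{K^+}$; see [21, Ch.~4] for these facts.
Therefore
$$
\log h_K\geq\log\frac{h_K}{h_{K^+}}\geq
\Bigl(\frac14-o(1)\Bigr)\log d_K .
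$$
The right side grows at least like $p\log p$. For large $p$ some
ideal class thus contains the reduced norm of no bad ideal. Any left
ideal with reduced norm in this class satisfies (c). Q.E.D.
\vspace{0.3cm}

{\bf 2.4. Proof of Theorem 2.} Take $N=I$ as in Proposition 2.1. The
variety $T/G$ is unirational of dimension $l(l-1)(p-1)$. By Theorem 4
it has no uniruled fibration. By [22] it is birational to a Mori
fiber space with terminal $\Q$-factorial total space $X$. The base of
this fiber space must be a point. So $X$ is a Fano variety of Picard
number one, and (i) holds.

By Theorem 4, the group $\Bir X$ is commensurable with $\Aut_GI$. The
endomorphisms of ${\cal D}$ commuting with $G$ are the right
multiplications. Hence $\Aut_GI$ is isomorphic to the group of units
of the right order of $I$.

Let $\Gamma$ be the subgroup of units of reduced norm one. Since
${\cal D}$ is a division algebra and $K$ has $s$ complex places and
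no real ones, $\Gamma$ is an irreducible cocompact arithmetic lattice
in ${\rm SL}_l(\C)^s$ [9]. Choose a torsion-free subgroup
$U\cong\Z^{s-1}$ of finite index in the group of units of $K$. It is
central, and the reduced norm acts on it as the $l$-th power map. So
$U\cap\Gamma=\{1\}$, and $\Gamma\times U$ has finite index in the
group of units of the order. This proves (ii) and completes the proof
of Theorem 2.

\section*{References}
{\small
\begin{enumerate}

\item Iskovskikh V.A. and Manin Yu.I., Three-dimensional quartics and
counterexamples to the L\"uroth problem, Math. USSR Sb. {\bf 15}
(1971), 141--166.

\item Iskovskikh V.A. and Pukhlikov A.V., Birational automorphisms of
multidimensional algebraic manifolds, J. Math. Sci. {\bf 82} (1996),
3528--3613.

\item Corti A., Pukhlikov A. and Reid M., Fano 3-fold hypersurfaces,
in: Explicit Birational Geometry of 3-folds, Cambridge Univ. Press,
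2000, 175--258.

\item Cheltsov I. and Park J., Weighted Fano threefold hypersurfaces,
J. reine angew. Math. {\bf 600} (2006), 81--116.

\item Blanc J., Lamy S. and Zimmermann S., Quotients of
higher-dimensional Cremona groups, Acta Math. {\bf 226} (2021),
211--318.

\item Blanc J. and Yasinsky E., Quotients of groups of birational
transformations of cubic del Pezzo fibrations, J. \'Ec. polytech.
Math. {\bf 7} (2020), 1089--1112.

\item Cantat S. and Zeghib A., Holomorphic actions, Kummer examples,
and Zimmer program, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012),
447--489.

\item Cantat S. and Xie J., Algebraic actions of discrete groups: the
$p$-adic method, Acta Math. {\bf 220} (2018), 239--295.

\item Margulis G.A., Discrete Subgroups of Semisimple Lie Groups,
Springer, 1991.

\item Pukhlikov A.V., Birational geometry of Fano direct products,
Izvestiya: Mathematics {\bf 69} (2005), 1225--1255.

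\item Matsumura H. and Monsky P., On the automorphisms of
hypersurfaces, J. Math. Kyoto Univ. {\bf 3} (1964), 347--361.

\item Graber T., Harris J. and Starr J., Families of rationally
connected varieties, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\item Amitsur S.A., Finite subgroups of division rings, Trans. Amer.
Math. Soc. {\bf 80} (1955), 361--386.

\item Ein L. and Lazarsfeld R., Singularities of theta divisors and
the birational geometry of irregular varieties, J. Amer. Math. Soc.
{\bf 10} (1997), 243--258.

\item Cheltsov I., Dubouloz A. and Kishimoto T., Toric $G$-solid Fano
threefolds, Selecta Math. {\bf 29} (2023), Paper No. 22.

\item Ein L., Musta\c t\u a M. and Yasuda T., Jet schemes, log
discrepancies and inversion of adjunction, Invent. Math. {\bf 153}
(2003), 519--535.

\item Boucksom S., Demailly J.-P., P\u aun M. and Peternell T., The
pseudo-effective cone of a compact K\"ahler manifold and varieties of
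negative Kodaira dimension, J. Algebraic Geom. {\bf 22} (2013),
201--248.

\item Koll\'ar J. and Mori S., Birational Geometry of Algebraic
Varieties, Cambridge Univ. Press, 1998.

\item Hara N. and Watanabe K.-i., $F$-regular and $F$-pure rings vs.
log terminal and log canonical singularities, J. Algebraic Geom.
{\bf 11} (2002), 363--392.

\item Reiner I., Maximal Orders, Academic Press, 1975.

\item Washington L.C., Introduction to Cyclotomic Fields, 2nd ed.,
Springer, 1997.

\item Birkar C., Cascini P., Hacon C.D. and McKernan J., Existence of
minimal models for varieties of log general type, J. Amer. Math. Soc.
{\bf 23} (2010), 405--468.

\end{enumerate}
}

\end{document}
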